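\documentclass{llncs}
\usepackage{amsmath,amssymb}
\usepackage[algoruled,vlined]{algorithm2e}
\newcommand{\Ot}{\widetilde{\mathcal{O}}}
\newcommand{\NC}{\mathsf{NC}}
\newcommand{\CC}{\mathsf{CC}}
\newcommand{\PP}{\mathsf{P}}

\begin{document}
\title{Fast-forwarding deferred acceptance\\ for stable flow problems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
The Gale-Shapley algorithm and its extension to stable flows proceed in rounds, each of which reacts to the previous one. We show that the outcome of $R$ rounds can be computed exactly in parallel time $\Ot(\sqrt R)$. The algorithm is deterministic, works for arbitrary networks and preference lists, and uses a number of processors polynomial in the size of the network and its total capacity.

The result rests on a depth reduction for the circuits that define the complexity class $\CC$: every comparator circuit of depth $d$ can be evaluated in parallel time $\Ot(\sqrt d)$. We replace the Boolean values by rational functions that preserve a half-plane, and follow these functions by analytic continuation.

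Finally, we give two limits of this speed-up. With capacities written in binary, the stable flow problem is $\PP$-complete. With substitutable choice functions given by oracles, there are markets in which no algorithm making polynomially many queries saves even one round over deferred acceptance.
\end{abstract}

\section{Introduction}

Deferred acceptance~\cite{GS62} is the standard way to compute a stable outcome in a market without money. Agents make proposals, the recipients hold on to the best ones and refuse the rest, and those who were refused propose again. All agents can act at once, so a single round is easy to parallelize. The sequence of rounds is another matter, because nobody knows where to propose next before the refusals are in.

The stable flow problem~\cite{Fle14,Ost08} carries this process over to networks. Each vertex is a trader who ranks its suppliers and its customers and sells as much as it buys. Proposals travel forward along the edges, and refusals travel backward. Stable marriage, college admissions and many-to-many matching are special cases. In this paper we ask whether one has to go through the rounds one by one in order to learn where they lead.

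\paragraph{Literature review.}
Fleiner~\cite{Fle14} proved that stable flows exist. His reduction and the algorithm of Dean and Munshi~\cite{DM10} yield one in $\mathcal O(|E|\log|V|)$ sequential time. Deferred acceptance for flows appears in~\cite{Ost08,CMS13}. Cseh and Matuschke~\cite{CM19}, whose work is our starting point, accelerate it by carrying out many proposals and refusals in a single augmentation. Their augmentations still follow one another.

The parallel complexity of stable matching is among the open problems of Gusfield and Irving~\cite{GI89}. Mayr and Subramanian~\cite{MS92,Sub94} showed that stable marriage and lexicographically first maximal matching are complete for the class $\CC$ of problems reducible to the evaluation of comparator circuits. They gave an $\Ot(\sqrt m)$-time parallel algorithm for comparator circuits of size~$m$. Feder, Megiddo and Plotkin~\cite{FMP00} obtained the same bound for stable matching with $m$ acceptable pairs, using an interior point method. These bounds depend on the size of the instance. For a circuit of depth $d$ with $d$ gates in each layer, they do not improve on evaluating one layer after the other. Cook, Filmus and L\^e~\cite{CFL14} gave oracle evidence for the conjecture that $\CC\not\subseteq\NC$. Much faster algorithms are known if some blocking pairs are tolerated~\cite{OR15,CC26}.

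\paragraph{Our contribution and structure.}
Section~\ref{sec:prel} fixes the notation.
\begin{itemize}
\item In Section~\ref{sec:alg} we prove that \emph{comparator circuits of depth $d$ can be evaluated in time $\Ot(\sqrt d)$}. The size enters the running time only through logarithms. To our knowledge, no bound of the form $\Ot(d^{1-\varepsilon})$ has appeared before. The theorem also allows gates of unbounded fan-in that model the entire decision of an agent.
\item In Section~\ref{sec:flow} we deduce that \emph{$R$ rounds of deferred acceptance take time $\Ot(\sqrt R)$}, for stable flows and hence for stable matchings with arbitrary quotas. This is a quadratic speed-up on every instance, up to logarithmic factors. For stable marriage it matches the bound of~\cite{FMP00} when $R=\Theta(m)$, and improves on it when $R$ is polynomially smaller.
\item In Section~\ref{sec:limits} we study the \emph{limits of the speed-up}. We prove $\PP$-completeness for binary capacities. For substitutable choice functions on $n$ students, we prove an unconditional lower bound of $\Omega((n/\log n)^{1/3})$ rounds of queries.
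\end{itemize}

Our algorithm draws on several known ideas. Replacing OR and AND by the series and parallel connection of resistors is classical, as is the fact that these operations preserve the right half-plane~\cite{Bru31}. Piecewise linear maps are lifted to subtraction-free rational maps in the geometric RSK correspondence~\cite{NY04}. Truncated Taylor series in a region free of singularities are the basis of Barvinok's method~\cite{Bar16}, and~\cite{FMP00} also follows a path of smoothed solutions. The square root comes from a new estimate: the errors of our lifting cancel to first order, so over $d$ layers they add up to only $\Ot(\sqrt d)$.

\section{Preliminaries}
\label{sec:prel}

An instance $(D,c,r)$ consists of a directed graph $D=(V,E)$, capacities $c:E\to\mathbb Z_{\ge0}$ and preferences~$r$. The source $s$ has no incoming edges and the sink $t$ has no outgoing edges. Every other vertex $v$ strictly ranks its incoming edges $\delta^-(v)$ and, separately, its outgoing edges $\delta^+(v)$. Parallel edges are allowed. A \emph{flow} is a function $f$ with $0\le f\le c$ that is conserved at all vertices except $s$ and~$t$. We write $C=\sum_e c(e)$.

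\begin{definition}[stable flow]
A directed walk of unsaturated edges \emph{blocks} $f$ if both of the following hold:
\begin{enumerate}
\item it starts at $s$, or its first vertex prefers its first edge to some outgoing edge with positive flow;
\item it ends at $t$, or its last vertex prefers its last edge to some incoming edge with positive flow.
\end{enumerate}
A flow is \emph{stable} if no walk blocks it.
\end{definition}

\begin{theorem}[Fleiner~\cite{Fle14}]
\label{th:fleiner}
Every instance has a stable flow, and one can be computed in polynomial time. All stable flows agree on the edges at $s$ and~$t$.
\end{theorem}

\begin{definition}[selector gate]
For $0\le K\le k$, a \emph{$(k,K)$-selector} has Boolean inputs $x_1,\dots,x_k$ and outputs $y_1,\dots,y_K,z_{K+1},\dots,z_k$, where
\begin{enumerate}
\item $y_j=1$ if and only if at least $j$ inputs are $1$;
\item $z_i=1$ if and only if $x_i=1$ and at least $K$ of $x_1,\dots,x_{i-1}$ are $1$.
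\end{enumerate}
\end{definition}

Thus a selector accepts the first $K$ ones and rejects the others. It has equally many ones among its inputs and its outputs. The $(2,1)$-selector maps $(x_1,x_2)$ to $(x_1\vee x_2,\,x_1\wedge x_2)$ and is called a \emph{comparator}.

A \emph{selector circuit} is an acyclic arrangement of selectors. Each \emph{wire} is either an input of the circuit or an output of a gate, and it feeds at most one gate input. The \emph{level} of a gate is the largest number of gates on a path ending in it. The \emph{depth} of the circuit is the largest level. A \emph{comparator circuit} is a selector circuit in which all gates are comparators.

\begin{problem}\textsc{selector circuit value}\\
\textsf{Input:} A selector circuit with $m$ wires and depth $d\ge1$, and a bit for each circuit input.\\
\textsf{Question:} Which bit does each wire carry?
\end{problem}

Running times refer to a deterministic PRAM with words of logarithmic length and polynomially many processors. The notation $\Ot$ hides factors polylogarithmic in the size of the instance. We use that iterated sums and products of integers, of integer matrices and of polynomials in a bounded number of variables, as well as integer division, are in $\NC$, that is, they take polylogarithmic time~\cite{BCP83,BCH86}.

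Let $\sigma_j$ be the $j$-th elementary symmetric polynomial, with $\sigma_0=1$ and $\sigma_{-1}=0$. We need two classical facts.
\begin{itemize}
\item \emph{Newton's inequalities}~\cite{HLP52} imply that for $x\in\mathbb R_{>0}^k$, the ratio $\sigma_j(x)/\sigma_{j-1}(x)$ is non-increasing in $j=1,\dots,k$.
\item \emph{The inequalities of Carath\'eodory and Harnack}~\cite{Dur83}: if $g(\zeta)=\sum_n a_n\zeta^n$ is holomorphic with positive real part for $|\zeta|<1$, and $a_0$ is real, then $|a_n|\le 2a_0$ for all $n$, and $\operatorname{Re}g(1/2)\ge a_0/3$.
\end{itemize}

\section{A square-root-time algorithm for selector circuits}
\label{sec:alg}

We attach to every wire $w$ a rational function $X_w(\gamma)$. At $\gamma=1$ all these functions equal~$1$. At $\gamma=2^{-L}$ with $L=\Ot(\sqrt d)$, they reveal the Boolean values. The algorithm gets from the first point to the second by halving $\gamma$. Each halving takes polylogarithmic time, however deep the circuit is.

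\subsection{Our algorithm}

\paragraph{Lifting a gate.}
For $x\in\mathbb R_{>0}^k$ write $\sigma_{i,j}=\sigma_j(x_1,\dots,x_i)$. The \emph{lifted outputs} of a $(k,K)$-selector are
\begin{equation}
\label{eq:lift}
Y_j=\frac{\sigma_{k,j}}{\sigma_{k,j-1}}\quad(1\le j\le K),\qquad
Z_i=\frac{x_i\,\sigma_{i-1,K}}{\sigma_{i,K}}\quad(K<i\le k).
\end{equation}
For a comparator, these are $x_1+x_2$ and $x_1x_2/(x_1+x_2)$.

\paragraph{Lifting the circuit.}
Every lifted output is passed through the \emph{damping map}
\[
M_\gamma(X)=\frac{X+\gamma}{1+\gamma X}.
\]
Let $x$ assign a positive number to every wire. For a gate output $w$, let $F_w(x,\gamma)$ be the result of evaluating the corresponding expression in~\eqref{eq:lift} on the inputs of the gate, and then applying~$M_\gamma$.

For a circuit input $w$, put $X_w(\gamma)=\gamma$ if its bit is $0$, and $X_w(\gamma)=1/\gamma$ if its bit is~$1$. For all other wires, define $X_w(\gamma)=F_w(X(\gamma),\gamma)$, level by level. Since $M_1$ is the constant $1$, we have $X_w(1)=1$ for all~$w$.

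\paragraph{Halving $\gamma$.}
Suppose $x$ approximates $X(\gamma)$ and is exact on the circuit inputs. For each gate output put $\mu_w=x_w/F_w(x,\gamma)$. Define functions of a new variable $\zeta$ by
\begin{equation}
\label{eq:g}
g_w(\zeta)=\begin{cases}
X_w\big(\gamma(1-\zeta)\big)&\text{if $w$ is a circuit input,}\\
\mu_w\,F_w\big(g(\zeta),\gamma(1-\zeta)\big)&\text{otherwise.}
\end{cases}
\end{equation}
The factors $\mu_w$ ensure that $g(0)=x$ exactly. Once the constant terms are known, each further Taylor coefficient of $g$ is the solution of a linear system. We compute a logarithmic number of coefficients and evaluate at $\zeta=1/2$.

The procedure is listed as Algorithm~\ref{alg:main}. Its parameters are
\[
\lambda=\lceil\log_2((d+1)m)\rceil,\qquad L=5\big\lceil\sqrt{d\lambda}\,\big\rceil+3\lambda+1,\qquad N=\lceil\log_2(64Ld)\rceil .
\]

\begin{algorithm}[h]
\caption{Evaluating a selector circuit}
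\label{alg:main}
Set $\gamma:=1$ and $x_w:=1$ for all wires $w$.\\
\While{$\gamma>2^{-L}$}{
Compute the Taylor coefficients $a_{0,w},\dots,a_{N,w}$ of every $g_w$ in~\eqref{eq:g}.\\
For every gate output $w$, set $x_w:=\sum_{n=0}^N a_{n,w}2^{-n}$, rounded to a multiple of $2^{-(L+N+1)}$.\\
Set $\gamma:=\gamma/2$, and $x_w:=X_w(\gamma)$ for every circuit input $w$.
}
\Return bit $1$ for the wires with $x_w>1$, and bit $0$ for all others.
\end{algorithm}

\subsection{Example run of the algorithm}

Consider the OR output $w$ of a single comparator. Its values at the first few points visited by the algorithm are as follows.
\[
\begin{array}{c|c|cccc}
\text{input bits}&X_w(\gamma)&\ \gamma=1\ &\ \gamma=1/2\ &\ \gamma=1/4\ &\ \gamma=1/8\\ \hline
(0,0)&3\gamma/(1+2\gamma^2)&1&1&2/3&4/11\\
(1,0)&\ (1+2\gamma^2)/(2\gamma+\gamma^3)\ &1&4/3&24/11&176/43
\end{array}
\]
For the bits $(0,0)$, the first iteration finds the series
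\[
g_w(\zeta)=1+\tfrac13\zeta-\tfrac29\zeta^2-\tfrac{14}{27}\zeta^3-\tfrac{44}{81}\zeta^4-\cdots .
\]
At $\zeta=1/2$, these five terms give about $1.012$ in place of the exact value~$1$.

The example also shows the difficulty. Before damping, two inputs equal to $\gamma$ produce the outputs $2\gamma$ and $\gamma/2$, although both stand for the bit~$0$. If a factor of $2$ could be lost at every level, we would need $d$ halvings. We will see that the gain on the second output prevents this.

\subsection{Analysis}

We begin with the analytic properties of the lifting. Let $\mathbb H$ denote the set of complex numbers with positive real part.

\begin{lemma}
\label{le:basic}
\begin{enumerate}
\item On positive inputs, every lifted output is non-decreasing in each variable and homogeneous of degree one.
\item If $\gamma$ and all entries of $x$ lie in $\mathbb H$, then $F_w$ is holomorphic at $(x,\gamma)$ and its value lies in $\mathbb H$.
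\item If $0<\gamma\le1$ and $x,x'$ are positive, then $\gamma\le F_w(x,\gamma)\le1/\gamma$ and
\[
|\ln F_w(x,\gamma)-\ln F_w(x',\gamma)|\le\max_u|\ln x_u-\ln x'_u|.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\rho_j=\sigma_j/\sigma_{j-1}$, and let $x_{-a}$ be $x$ without its $a$-th entry. We have $j\sigma_j(x)=\sum_a x_a\sigma_{j-1}(x_{-a})$ and $\sigma_{j-1}(x)=\sigma_{j-1}(x_{-a})+x_a\sigma_{j-2}(x_{-a})$. For $j\ge2$ this yields the identity of Marcus and Lopes~\cite{ML57},
\[
\rho_j(x)=\frac1j\sum_a\Big(\frac1{x_a}+\frac1{\rho_{j-1}(x_{-a})}\Big)^{-1}.
\]
Moreover, $\rho_1(x)=\sum_a x_a$ and $Y_j=\rho_j(x)$. If $K=0$ then $Z_i=x_i$, and otherwise $1/Z_i=1/x_i+1/\rho_K(x_1,\dots,x_{i-1})$. So every lifted output is built from the inputs by sums, positive multiples and the operation $(A,B)\mapsto(1/A+1/B)^{-1}$. These operations are monotone and homogeneous, and they map $\mathbb H$ holomorphically to itself. This proves point~1.

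For $X,\gamma\in\mathbb H$ we have $1+\gamma X\ne0$ and
\[
\frac{1-M_\gamma(X)}{1+M_\gamma(X)}=\frac{1-X}{1+X}\cdot\frac{1-\gamma}{1+\gamma}.
\]
A number $X$ lies in $\mathbb H$ exactly if $|1-X|<|1+X|$. Hence $M_\gamma(X)\in\mathbb H$, which proves point~2.

By point~1, lifted outputs satisfy the Lipschitz bound of point~3. The derivative of $\ln M_\gamma(X)$ with respect to $\ln X$ is $\frac X{X+\gamma}-\frac{\gamma X}{1+\gamma X}\in[-1,1]$, so damping preserves this bound. Finally, $M_\gamma$ maps $(0,\infty)$ into $[\gamma,1/\gamma]$.\qed
\end{proof}

The next two lemmas control the error made by one gate.

\begin{lemma}
\label{le:product}
On positive inputs $x$, the product of all lifted outputs of a selector is $x_1\cdots x_k$. The product of any $\ell$ of them is at most $\sigma_\ell(x)$, and the product of their reciprocals is at most $\sigma_\ell(1/x_1,\dots,1/x_k)$.
\end{lemma}

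\begin{proof}
The first statement follows by telescoping, as $\sigma_{K,K}=x_1\cdots x_K$.

By Newton's inequalities, the product of any $j$ of the outputs $Y_1,\dots,Y_K$ is at most $Y_1\cdots Y_j=\sigma_{k,j}$. Fix $I\subseteq\{K+1,\dots,k\}$. Let $n_i$ be the number of indices $a\in I$ with $a\le i$, and let $\Pi_i$ be the product of $Z_a$ over these indices. We show by induction on $i=K,\dots,k$ that
\[
\Pi_i\,\sigma_{i,j}\le\sigma_{i,j+n_i}\qquad\text{for all }0\le j\le K.
\]
This is trivial for $i=K$, and for $i=k$ it gives the second statement. Let $i>K$, and recall that $\sigma_{i,j}=\sigma_{i-1,j}+x_i\sigma_{i-1,j-1}$.

If $i\notin I$, the induction hypothesis gives
\[
\Pi_i\sigma_{i,j}\le\sigma_{i-1,j+n_i}+x_i\sigma_{i-1,j-1+n_i}=\sigma_{i,j+n_i}.
\]
Now let $i\in I$. By Newton's inequalities, $\sigma_{i,j}/\sigma_{i-1,j}=1+x_i\sigma_{i-1,j-1}/\sigma_{i-1,j}$ is non-decreasing in $j\le K$. Comparing $j$ with $K$ gives $Z_i\sigma_{i,j}\le x_i\sigma_{i-1,j}$. Therefore
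\[
\Pi_i\sigma_{i,j}\le x_i\Pi_{i-1}\sigma_{i-1,j}\le x_i\sigma_{i-1,j+n_i-1}\le\sigma_{i,j+n_i}.
\]

For the last statement, the product of the reciprocals of $\ell$ outputs equals the product of the other $k-\ell$ outputs divided by $x_1\cdots x_k$. It is thus at most $\sigma_{k-\ell}(x)/(x_1\cdots x_k)=\sigma_\ell(1/x_1,\dots,1/x_k)$.\qed
\end{proof}

Now fix bits on the inputs of a selector. They divide the inputs into \emph{$0$-inputs} and \emph{$1$-inputs}, and the Boolean gate divides the outputs into \emph{$0$-outputs} and \emph{$1$-outputs}. The following lemma assumes no relation between the bits and the numbers~$x_i$. Its essential feature is that the exponent $2\theta^2$ has no term linear in~$\theta$.

\begin{lemma}
\label{le:power}
Let $x$ be positive, let $U_o$ denote the lifted value of output $o$, and let $0<\theta\le1/2$. Then
\[
\sum_{0\text{-outputs }o}U_o^{\theta}\le e^{2\theta^2}\!\!\sum_{0\text{-inputs }i}x_i^{\theta}
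\qquad\text{and}\qquad
\sum_{1\text{-outputs }o}U_o^{-\theta}\le e^{2\theta^2}\!\!\sum_{1\text{-inputs }i}x_i^{-\theta}.
\]
\end{lemma}

\begin{proof}
We first show that for every positive $x$,
\begin{equation}
\label{eq:ones}
\prod_{1\text{-outputs}}U_o\ge\prod_{1\text{-inputs}}x_i
\qquad\text{and}\qquad
\prod_{0\text{-outputs}}U_o\le\prod_{0\text{-inputs}}x_i .
\end{equation}
By Lemma~\ref{le:product}, the two inequalities are equivalent. Let $n$ be the number of $1$-inputs. If $n\le K$, the product of the $1$-outputs is $\sigma_{k,n}$, and one term of this sum is the product of the $1$-inputs. If $n>K$, let $p$ be the position of the $K$-th $1$-input, with $p=0$ if $K=0$, and let $I$ be the set of $1$-inputs after~$p$. Each ratio $\sigma_{i-1,K}/\sigma_{i,K}$ with $i>p$ is at most $1$, and these ratios telescope. So the product of the $1$-outputs is
\[
\sigma_{k,K}\prod_{i\in I}\frac{x_i\sigma_{i-1,K}}{\sigma_{i,K}}\ \ge\ \sigma_{p,K}\prod_{i\in I}x_i .
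\]
One term of $\sigma_{p,K}$ is the product of the first $K$ of the $1$-inputs. This proves~\eqref{eq:ones}.

Let $x^0$ be the vector of values on the $0$-inputs, and let $S$ be a set of $0$-outputs. Raise all $1$-inputs to a large value $T$, and call the new input vector~$x^T$. No output decreases, by Lemma~\ref{le:basic}. Apply Lemma~\ref{le:product} at $x^T$ to $S$ together with all $1$-outputs. By~\eqref{eq:ones}, the latter contribute at least $T^n$ to the product. Hence
\[
\prod_{o\in S}U_o\le\lim_{T\to\infty}T^{-n}\sigma_{|S|+n}(x^T)=\sigma_{|S|}(x^0).
\]
For $\tau>0$, choose $S$ to be the set of $0$-outputs with $U_o>\tau$. We obtain
\[
\prod_{0\text{-outputs}}\max\{1,U_o/\tau\}\le\tau^{-|S|}\sigma_{|S|}(x^0)\le\prod_{0\text{-inputs}}(1+x_i/\tau).
\]
Take logarithms, and integrate against $\theta^2\tau^{\theta-1}\,d\tau$ over $(0,\infty)$. Integration by parts gives
\[
\theta^2\!\int_0^U\!\ln(U/\tau)\,\tau^{\theta-1}d\tau=U^\theta,\qquad
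\theta^2\!\int_0^\infty\!\ln(1+x/\tau)\,\tau^{\theta-1}d\tau=\frac{\pi\theta}{\sin\pi\theta}\,x^\theta .
\]
The function $\ln\frac{\pi\theta}{\sin\pi\theta}=-\sum_{j\ge1}\ln(1-\theta^2/j^2)$ is a power series in $\theta^2$ with positive coefficients and no constant term. For $\theta\le1/2$ it is therefore at most $4\theta^2\ln(\pi/2)\le2\theta^2$. This proves the first inequality.

For the second, let $S$ be a set of $1$-outputs and lower all $0$-inputs to $1/T$. No reciprocal of an output decreases, and by~\eqref{eq:ones} the reciprocals of the $0$-outputs have product at least $T^{k-n}$. The last statement of Lemma~\ref{le:product} now shows, as $T\to\infty$, that $\prod_{o\in S}1/U_o$ is at most $\sigma_{|S|}$ of the reciprocals of the $1$-inputs. The same integration completes the proof.\qed
\end{proof}

We can now show that $L$ halvings are enough.

\begin{lemma}
\label{le:separate}
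Let $\gamma=2^{-L}$. If wire $w$ carries the bit $0$, then $X_w(\gamma)\le1/2$. If it carries the bit $1$, then $X_w(\gamma)\ge2$.
\end{lemma}

\begin{proof}
Call a wire \emph{live after level $\ell$} if it is a circuit input or an output of a gate of level at most $\ell$, and it is not read by a gate of level at most~$\ell$. Every wire is live after some level. Let $\Phi_\ell$ be the sum of $X_w(\gamma)^\theta$ over the wires that are live after level $\ell$ and carry the bit~$0$.

Clearly $\Phi_0\le m\gamma^\theta$. The gates of level $\ell$ read disjoint sets of wires, all live after level $\ell-1$. Furthermore, $M_\gamma(U)^\theta\le(U+\gamma)^\theta\le U^\theta+\gamma^\theta$. Lemma~\ref{le:power} thus gives $\Phi_\ell\le e^{2\theta^2}\Phi_{\ell-1}+m\gamma^\theta$, and so $\Phi_\ell\le(d+1)m\,e^{2\theta^2d}\gamma^\theta$ for all $\ell\le d$. Every wire with bit $0$ therefore satisfies
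\[
X_w(\gamma)\le\gamma\exp(\lambda/\theta+2\theta d).
\]
Choose $\theta=\min\{1/2,\sqrt{\lambda/(2d)}\}$. If $\theta<1/2$, the exponent equals $2\sqrt{2d\lambda}$. Otherwise $d\le2\lambda$, and the exponent is $2\lambda+d\le2\lambda+\sqrt{2d\lambda}$. In both cases it is at most $(L-1)\ln2$, so $X_w(\gamma)\le1/2$.

Since $1/M_\gamma(U)=M_\gamma(1/U)$, the same argument applies to the sum of $X_w(\gamma)^{-\theta}$ over the live wires with bit~$1$.\qed
\end{proof}

It remains to analyze a single iteration. For a positive vector $x$ that is exact on the circuit inputs, define its \emph{defect} at $\gamma$ as the maximum of $|\ln x_w-\ln F_w(x,\gamma)|$ over all gate outputs~$w$.

\begin{lemma}
\label{le:step}
Suppose an iteration of Algorithm~\ref{alg:main} starts with defect $\eta\le1/2$. Then it ends with a positive vector of defect at most $\eta+2^{5-N}$, and it can be carried out in $\NC$.
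\end{lemma}

\begin{proof}
\emph{Accuracy.} For $|\zeta|<1$ we have $\gamma(1-\zeta)\in\mathbb H$. By Lemma~\ref{le:basic} and induction on the level, every $g_w$ is holomorphic with positive real part on the unit disk. Its coefficients are real. By the inequalities of Carath\'eodory and Harnack, truncation after order $N$ changes $g_w(1/2)$ by at most
\[
2a_{0,w}\sum_{n>N}2^{-n}\le6\cdot2^{-N}g_w(1/2).
\]
For a gate output, $|\ln\mu_w|\le\eta$ and point~3 of Lemma~\ref{le:basic} give $2^{-L-1}\le g_w(1/2)\le2^{L+1}$. Rounding thus adds a relative error of at most $2^{-N}$. Hence the new $x_w$ is positive and $|\ln x_w-\ln g_w(1/2)|\le2^{4-N}$. By~\eqref{eq:g}, the vector $g(1/2)$ has defect $\eta$ at $\gamma/2$. By Lemma~\ref{le:basic}, the new $x$ has defect at most $\eta+2\cdot2^{4-N}$.

\emph{Computing the coefficients.} Let $a_n$ be the vector of the $n$-th Taylor coefficients, so $a_0=x$. For $n\ge1$, comparing coefficients in~\eqref{eq:g} gives
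\[
a_n=Ja_n+b_n .
\]
For a gate output $w$, we have $J_{wu}=\mu_w\,\partial F_w/\partial x_u(x,\gamma)$. The entry $b_{n,w}$ is the coefficient of $\zeta^n$ on the right side of~\eqref{eq:g} when $g$ is replaced by its truncation after order $n-1$. For a circuit input, the row of $J$ is zero and $b_{n,w}$ is the known coefficient of $\gamma(1-\zeta)$ or of its reciprocal.

The circuit has depth $d$, so $J^{d+1}=0$ and $a_n=(I+J+\dots+J^d)b_n$. The elementary symmetric polynomials of truncated series $g_1,g_2,\dots$ are the coefficients of $\prod_i(1+\xi g_i)$ in a further variable~$\xi$. A power series is inverted up to order $N$ by a geometric series. Hence $J$, $b_n$ and $a_n$ can be computed exactly in $\NC$ from $a_0,\dots,a_{n-1}$. There are $N=\mathcal O(\log m)$ such stages.

\emph{Size of the numbers.} We must check that the numbers keep polynomial length through these stages. The entries of $x$ have $\mathcal O(L+N)$ bits. After clearing denominators, $\mu_wF_w(x+h,\gamma(1-\zeta))$ is a quotient $A_w/B_w$ of integer polynomials in $(h,\zeta)$, where $B_w(0)$ is positive and has polynomial length. Put $\Delta=2^L\prod_wB_w(0)$. In the expansion of $A_w/B_w$, the terms of degree $\ell$ have coefficients in $\Delta^{-(\ell+1)}\mathbb Z$. In particular, $I+J+\dots+J^d$ has entries in $\Delta^{-2d}\mathbb Z$.

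Let $\Gamma=\Delta^{2d+3}$. We claim that the entries of $a_n$ lie in $\Gamma^{-(2n-1)}\mathbb Z$ for all $n\ge1$. The circuit inputs and the linear term in $\zeta$ contribute elements of $\Delta^{-2d-2}\mathbb Z$. Every other contribution comes from a monomial of degree $\ell\ge2$, evaluated at $\ell$ coefficients of positive orders summing to $n$; here $\zeta$ counts as a series with first coefficient~$1$. By induction, such a contribution lies in $\Gamma^{-(2n-\ell)}\Delta^{-(\ell+1+2d)}\mathbb Z$. The claim follows from $\ell+1+2d\le(\ell-1)(2d+3)$.

After each stage, we use exact division to write $a_n$ over the denominator $\Gamma^{2n-1}$. As $|a_{n,w}|\le2x_w$, all numerators have polynomial length.\qed
\end{proof}

\begin{theorem}
\label{th:main}
Algorithm~\ref{alg:main} solves \textsc{selector circuit value} in time $\mathcal O(\sqrt d\,\log^{\mathcal O(1)}m)$ with $m^{\mathcal O(1)}$ processors. In particular, this bound holds for all comparator circuits with $m$ wires and depth~$d$.
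\end{theorem}

\begin{proof}
The initial defect is $0$. By Lemma~\ref{le:step}, the defect never exceeds $L2^{5-N}\le1/(2d)$. By point~3 of Lemma~\ref{le:basic} and induction on the level, the final vector satisfies
\[
|\ln x_w-\ln X_w(2^{-L})|\le1/2<\ln2
\]
on every wire. Lemma~\ref{le:separate} shows that all returned bits are correct. There are $L=\mathcal O(\sqrt{d\log m}+\log m)$ iterations, each of which takes polylogarithmic time.\qed
\end{proof}

\section{Stable flows in square-root time}
\label{sec:flow}

\subsection{Problem definition}

We first state the version of deferred acceptance whose rounds we count. Replace each edge $e$ by $c(e)$ parallel edges of capacity $1$, ranked consecutively in the place of $e$ at both ends. A \emph{state} consists of a set $P$ of proposed edges and a set $Q$ of refused edges. Initially $P=\delta^+(s)$ and $Q=\emptyset$.

In one \emph{round}, all vertices $v\ne s,t$ act simultaneously. Let $K_v=|\delta^+(v)|$, and let $n_v=|P\cap\delta^-(v)|+|Q\cap\delta^+(v)|$ count the units offered or returned to $v$ so far. In the new state,
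\begin{itemize}
\item the proposed edges leaving $v$ are its $\min\{n_v,K_v\}$ best outgoing edges;
\item the refused edges entering $v$ are the $\max\{0,n_v-K_v\}$ worst edges of $P\cap\delta^-(v)$.
\end{itemize}
Edges leaving $s$ stay proposed, and edges entering $t$ are never refused. The process stops after the first round that changes nothing. Let $R$ be the number of rounds. The \emph{outcome} sends one unit along each edge of $P\setminus Q$.

\begin{problem}\textsc{da outcome}\\
\textsf{Input:} An instance $(D,c,r)$ with capacities written in unary.\\
\textsf{Question:} What is the outcome of deferred acceptance?
\end{problem}

The next lemma is essentially known~\cite{Ost08,CMS13}. We include a proof for our formulation.

\begin{lemma}
The process stops after $R\le2C+1$ rounds, and its outcome is a stable flow.
\end{lemma}

\begin{proof}
An edge entering $v$ is refused exactly if it is proposed and the better proposed edges entering $v$, together with the refused edges leaving $v$, number at least~$K_v$. So the new state is an inclusion-monotone function of the old one. The first round removes nothing, hence $P$ and $Q$ only grow, and $R\le2C+1$.

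In the final state $Q\subseteq P$. The inflow of $v$ is $|P\cap\delta^-(v)|-\max\{0,n_v-K_v\}$, and its outflow is $\min\{n_v,K_v\}-|Q\cap\delta^+(v)|$. These numbers are equal.

A blocking walk in the original network yields one in the unit-capacity network, by choosing an unsaturated copy of each edge. Its first edge leaves $s$ or is preferred to a proposed edge, so it is proposed. Being unsaturated, it is refused. A vertex that refuses an edge has proposed all of its outgoing edges, so by induction every edge of the walk is refused. Then the last vertex is not $t$, and it has also refused every proposed edge that is worse than the last edge of the walk. Thus the walk does not block.\qed
\end{proof}

\subsection{Fast-forwarding}

Subramanian~\cite{Sub94} simulated proposals and refusals by comparators. With selectors, a whole round becomes a single layer, whatever the degrees and capacities are.

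\begin{theorem}
\label{th:flow}
The state of deferred acceptance after $d$ rounds can be computed in time $\Ot(\sqrt d)$, and \textsc{da outcome} can be solved in time $\Ot(\sqrt R)$. The number of processors is polynomial in $|V|+|E|+C$, and $R$ need not be known in advance.
\end{theorem}

\begin{proof}
We may assume $d\le 2C+1$. Represent a state by two bits for each unit edge, recording its membership in $P$ and in~$Q$. For each round and each vertex $v\ne s,t$, take a selector with $K=K_v$. Its first $K_v$ inputs are the $Q$-bits of the edges leaving~$v$. The remaining inputs are the $P$-bits of the edges entering $v$, from best to worst.

The gate receives $n_v$ ones. Hence $y_j$ is the new $P$-bit of the $j$-th best outgoing edge. The outputs $z_i$ mark the ones after the first $K_v$, so they are the new $Q$-bits of the incoming edges. The initial state, the $P$-bits at $s$ and the $Q$-bits at $t$ are circuit inputs. A $P$-bit is read only by the head of its edge, and a $Q$-bit only by the tail. So $d$ rounds form a selector circuit of depth at most $d$ with $\mathcal O(Cd)$ wires, and Theorem~\ref{th:main} applies.

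To find the outcome, try $d=1,2,4,\dots$ until the last two states coincide. This happens for some $d<2R$, and the running times sum to $\Ot(\sqrt R)$.\qed
\end{proof}

\subsection{Stable matchings}

To model college admissions, join $s$ to every student and every student to each acceptable college by edges of capacity~$1$. Join each college to $t$ by an edge whose capacity is its quota, which we may assume to be at most the number of students. One round of the Gale-Shapley algorithm, in which all free students apply at once, corresponds to two of our rounds.

\begin{corollary}
If the student-proposing Gale-Shapley algorithm takes $R$ rounds on an instance with arbitrary quotas, then the student-optimal stable matching can be computed in time $\Ot(\sqrt R)$.
\end{corollary}

For example, suppose there are $h$ colleges, and each student ranks her acceptable colleges according to one common order. The colleges' rankings are arbitrary. By induction, the $j$-th college in the common order receives no application after round~$j$. The stable matching is thus found in time $\Ot(\sqrt h)$, and the number of students matters only through logarithms.

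\section{Limits of the speed-up}
\label{sec:limits}

Theorem~\ref{th:flow} assumes capacities written in unary and preferences given by lists. We now examine these two assumptions.

\subsection{Capacities in binary}

Large capacities allow a network to copy a bit. We use geometrically decreasing capacities, as Goldschlager, Shaw and Staples~\cite{GSS82} did for maximum flows.

\begin{theorem}
\label{th:pcomplete}
With capacities written in binary, it is $\PP$-complete to decide whether a given edge entering $t$ carries flow in the stable flows. This holds even for acyclic networks.
\end{theorem}

\begin{proof}
Membership follows from Theorem~\ref{th:fleiner}. Evaluating a layered circuit of AND and OR gates with fan-in two and fan-out at most two is $\PP$-complete~\cite{GHR95}. Take such a circuit with $d$ layers, and create a vertex for each gate.

For a gate in layer $\ell$, let $u=2^{d-\ell}$. Its vertex has two \emph{signal edges} of capacity $u$, which lead to its successors, or to $t$ where a successor is missing. It also has a \emph{spill edge} to $t$ of capacity~$2u$. An AND vertex ranks the spill edge first, and an OR vertex ranks it last. A vertex in layer $1$ receives an edge of capacity $2^d$ from $s$ for each true input. All other rankings are arbitrary. The construction needs logarithmic space.

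A vertex in layer $\ell$ has outgoing capacity $4u$ and incoming capacity at most~$4u$. If an edge entering it is unsaturated, then so is some edge leaving it. Hence every unsaturated edge begins an unsaturated walk to~$t$. Consequently, a stable flow saturates all edges leaving $s$, and every vertex fills its outgoing edges in order of preference.

By induction on the layer, the vertex of a gate with $j$ true inputs receives $2uj$ units. Its signal edges are saturated if the gate is true, and empty otherwise. So a signal edge of the output gate carries flow if and only if the circuit evaluates to true.\qed
\end{proof}

On these networks nothing is ever refused, and $R\le d+1$. Extending Theorem~\ref{th:flow} to binary capacities would therefore give the same depth reduction for all circuits of the above kind.

\subsection{Choice functions}

In the more general model of college admissions, a college is given by a \emph{choice function}, which selects a subset from every set of applicants. The function is \emph{substitutable} if the set of rejected applicants only grows when applicants are added. It is \emph{size-monotone} if the number of selected applicants does not decrease when applicants are added. A matching is stable if every college selects all its students, and no student prefers a college that would select her if she were added to its students.

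We allow an algorithm to query the choice functions in rounds, with unlimited computation in between. The next proof hides a chain of random sets that can be uncovered only one at a time. This scheme is familiar from~\cite{KUW88,CFL14,CCK21}; we realize it with choice functions that have both of the above properties.

\begin{theorem}
\label{th:oracle}
For all integers $d,q\ge2$, there is a distribution on markets with $\mathcal O(d^3\log q)$ students and substitutable, size-monotone choice functions with the following properties.
\begin{enumerate}
\item Deferred acceptance finds the unique stable matching in $d$ rounds.
\item Any randomized algorithm that makes at most $q$ queries in at most $d-1$ rounds finds it with probability at most $1/5$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $b=16d\lceil\ln(40q)\rceil$ and $n=8db$, and write $[n]=\{1,\dots,n\}$. Choose sets $S_0,\dots,S_d\subseteq[n]$ of size $n/2$ independently and uniformly at random. For $1\le j\le d$ and $X\subseteq[n]$, put
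\[
\alpha=|X\cap S_{j-1}|,\qquad\beta=\big|S_j\cap[\,|X|\,]\big|,\qquad\nu=\operatorname{median}(\alpha-b,\ \beta,\ \alpha+b).
\]
Let $G_j(X)$ consist of the $\nu$ smallest elements of $S_j$ and the $|X|-\nu$ smallest elements of $[n]\setminus S_j$. This is well defined, because $\nu$ lies between $\alpha$ and $\beta$, so both $\nu$ and $|X|-\nu$ lie in $[0,n/2]$. Adding an element to $X$ raises $\nu$ by $0$ or $1$, and hence adds exactly one element to $G_j(X)$. Moreover,
\begin{equation}
\label{eq:default}
G_j(X)=[\,|X|\,]\qquad\text{whenever }|\alpha-\beta|\le b .
\end{equation}

The colleges are $1,\dots,d$. There is a student $(0,i)$ for each $i\in S_0$, and a student $(j,i)$ for all $j\in[d]$ and $i\in[n]$. Student $(j,i)$ lists college $j$ and then college $j+1$, as far as they exist. Suppose the students $(j-1,i)$ with $i\in X$ and the students $(j,i)$ with $i\in Y$ apply to college~$j$. The college rejects exactly the students $(j,i)$ with $i\in G_j(X)\cap Y$. An additional applicant enlarges the rejected set by at most one student and removes nobody from it. Thus the choice function is substitutable and size-monotone.

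Put $X_0=S_0$ and $X_j=G_j(X_{j-1})$. We show by induction that in a stable matching, student $(j,i)$ misses college $j$ exactly if $i\in X_j$. College $j$ never rejects a student $(j-1,i)$, so it holds exactly those with $i\in X_{j-1}$. It then rejects $(j,i)$ for $i\in X_j$. Every other student $(j,i)$ is selected and ranks it first, so she must be assigned to it. The resulting matching is stable, and deferred acceptance reaches it in $d$ rounds, rejecting $X_j$ in round~$j$. As $\nu\ge\alpha-b$, we have
\[
|X_d|=n/2\qquad\text{and}\qquad|X_d\cap S_d|\ge n/2-db=3n/8 .
\]

Fix the random bits of an algorithm and give it $S_0$. We may assume that it queries the maps $G_j$ directly. Consider an \emph{idealized run}, in which a query $G_j(X)$ in round $\ell$ is answered truthfully if $j\le\ell$, and by $[\,|X|\,]$ if $j>\ell$. In this run, the queries of round $\ell$ depend only on $S_0,\dots,S_{\ell-1}$. So for a query with $j>\ell$, both $\alpha$ and $\beta$ are hypergeometric with mean $|X|/2$. By Hoeffding's inequality~\cite{Hoe63},
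\[
\Pr\big[|\alpha-\beta|>b\big]\le4e^{-b^2/(2n)}\le\frac1{10q}.
\]
By~\eqref{eq:default} and a union bound, the real and the idealized run coincide with probability at least $9/10$.

After $d-1$ rounds, the output of the idealized run is independent of~$S_d$. A set of size $n/2$ that is independent of $S_d$ meets it in at least $3n/8$ elements with probability at most $e^{-n/16}<1/10$. The stable matching determines $X_d$, so the algorithm succeeds with probability at most $1/5$.\qed
\end{proof}

In particular, an algorithm with polynomially many queries needs $\Omega((n/\log n)^{1/3})$ rounds on markets with $n$ students. The speed-up of Theorem~\ref{th:flow} thus depends on the structure of preference lists, and not merely on substitutability.

\section{Conclusion and open problems}

We have established four results:
\begin{enumerate}
\item comparator circuits of depth $d$ can be evaluated in parallel time $\Ot(\sqrt d)$;
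\item $R$ rounds of deferred acceptance for stable flows with unary capacities can be simulated in time $\Ot(\sqrt R)$;
\item the stable flow problem with binary capacities is $\PP$-complete;
\item for substitutable choice functions given by oracles, deferred acceptance can be optimal in its number of rounds.
\end{enumerate}

We have not decided whether stable matching is in $\NC$. A natural next step is to lower the exponent $1/2$ in Theorem~\ref{th:main}. Each halving of $\gamma$ is already in $\NC$, so the only obstacle in our approach is the number of halvings needed in Lemma~\ref{le:separate}.

We made no attempt to economize on processors, and it would be interesting to obtain a polynomial speed-up with nearly linear work. Finally, one may ask which choice functions between preference lists and general substitutes admit a lifting that satisfies Lemmas~\ref{le:basic} and~\ref{le:power}. Greedy choice in a graphic matroid is a natural first case.

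\end{document}
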